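\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{por}[thm]{Porism}
\newcommand{\Met}{\mathcal{X}}
\newcommand{\BS}{\mathcal{B}}
\newcommand{\Tri}{\mathcal{T}}
\title{Counting simple closed geodesics on surfaces with large cone-angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We extend Mirzakhani's asymptotic count of simple closed geodesics to closed hyperbolic surfaces with arbitrary cone-angles. Outside a closed null set of metrics, the number of simple closed geodesics of length at most $L$ is either bounded or asymptotic to a multiple of $L^e$, for an integer $e\geq2$ which depends on the metric. In genus $g\geq2$ with one cone-angle $\theta$, the largest exponent is $\max\{6g-4-\lfloor\theta/\pi\rfloor,\,2g\}$. The proof rests on a Birman--Series theorem in the space of metrics.
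\end{abstract}

\section*{Introduction}

Birman and Series \cite{BS} showed that the complete simple geodesics on a hyperbolic surface cover a nowhere dense set of measure zero. Their theorem underlies McShane's identity \cite{Mc}
\[
\sum_\gamma\frac1{1+\exp\ell\gamma}=\frac12,
\]
summed over the simple closed geodesics of a one-cusped torus. Mirzakhani extended the identity to bordered surfaces and used it to compute Weil--Petersson volumes \cite{M1}. From these volumes she deduced that, in genus $g$ with $n$ cusps, the number of simple closed geodesics of length at most $L$ is asymptotic to a multiple of $L^{6g-6+2n}$ \cite{M2}.

Tan, Wong and Zhang \cite{TWZ} carried the identity over to cone-angles at most $\pi$, where pants decompositions are still available; see \cite{JL} for the resulting volume recursion. Larger angles need other methods. Huang \cite{Hu} proved a Birman--Series theorem for arbitrary angles, and obtained from it an identity on a closed surface with a marked point, which is a cone-point of angle $2\pi$. Anagnostou, Mullane and Norbury \cite{AMN} computed the volumes for angles below $2\pi$ by algebraic geometry.

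To our knowledge, the counting theorem has had no counterpart for large angles. One can count homotopy classes by the lengths of their shortest representatives, in the manner of \cite{EPS}, but these representatives are usually broken at the cone-points. The asymptotic results that we know for unbroken geodesics, such as those for orbifolds \cite{ES} and regular tetrahedra \cite{BoS}, concern angles at most $\pi$. For general angles we know only the polynomial upper bound that follows from Huang's argument. The obstacle is that the mapping class group no longer preserves the set of curves which have a geodesic representative.

Here we solve the counting problem for almost every cone surface. Let $X$ be a closed hyperbolic surface of genus $g$ with cone-angles $\theta_1,\dots,\theta_n$. Let $N_X(L)$ be the number of its simple closed geodesics which miss the cone-points and have length at most $L$. Our main result, Theorem~\ref{main}, says that outside a closed null set of metrics, $N_X$ is either bounded or satisfies
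\[
N_X(L)\sim a(X)\,L^{e(X)},\qquad a(X)>0,
\]
for an integer $e(X)$ between $2$ and
\begin{equation}\label{d}
d(\theta):=\max\Big\{6g-6+2n-\sum_i\Big\lfloor\frac{\theta_i}{\pi}\Big\rfloor,\ \ 4g-3+n-\sum_i\Big\lfloor\frac{\theta_i}{2\pi}\Big\rfloor\Big\}.
\end{equation}
The bound is attained for a wide range of angles, including every angle not in $\pi\mathbb Z$ when $n=1$ and $g\geq2$. In this sense each multiple of $\pi$ in a cone-angle costs one power of $L$, until the second term of \eqref{d} takes over. Unlike Mirzakhani's exponent, $e(X)$ is not determined by the topology and the angles.

The first step is to show that, for almost every metric, the complete simple geodesics stay a definite distance from the cone-points. It follows that the simple closed geodesics are exactly the curves carried by finitely many train tracks. We then count the connected curves on these tracks, using an equidistribution theorem of Delecroix, Goujard, Zograf and Zorich \cite{DGZZ1,DGZZ2} for square-tiled surfaces.

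Throughout, $S$ is a closed oriented surface and $C\subset S$ is a set of $n\geq1$ points. We write $\Met$ for the space of marked hyperbolic metrics with cone-points at $C$. The angles are arbitrary positive numbers, and they vary over $\Met$. Every such metric has a geodesic triangulation with vertex set $C$, and edge lengths give analytic charts on $\Met$ (see \cite{Mo}). Null sets are defined using these charts. A \emph{geodesic} never meets $C$, and isotopies take place in $S\setminus C$.

\section{Birman--Series theorem}

\begin{thm}\label{bs}
Let $\BS$ be the set of $X\in\Met$ for which there are metrics $X_m\to X$, and complete simple geodesics in $X_m$, whose distances from $C$ tend to zero. Then $\BS$ is closed and has measure zero. In particular, it is nowhere dense.
\end{thm}

To compare this with the classical theorem, take one cone-point $p$ of angle $2\pi$. Then $X\in\BS$ exactly when $p$ lies on a complete simple geodesic of the underlying smooth surface.

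The proof has three steps.
\begin{enumerate}
\item Encode a geodesic by the edges of a triangulation that it crosses. Simple geodesics produce polynomially many words of length $T$.
\item Show that such a word determines the distance from the geodesic to a given vertex, as a function of the metric, up to an error exponentially small in $T$.
\item Show that where this distance vanishes, its gradient is bounded below. Each word then accounts for an exponentially thin part of $\BS$.
\end{enumerate}
The first two steps follow the pattern of \cite{BS,Hu}. The third uses a version of Thurston's strip deformations \cite{Th2,DGK}, with exponentially decaying width.

\subsection{Notation and proof}

Fix a triangulation $\Tri$ and a compact set of metrics in its chart. The letters $c,K$ denote positive constants which are uniform on this set and may change from line to line.

A \emph{word} is a non-backtracking path in the dual graph of $\Tri$. We record it as a sequence of edges $(e_j)$, where $e_j$ and $e_{j+1}$ are different sides of a triangle $\Delta_j$. In any metric, a word unfolds to a chain of triangles in $\mathbb H^2$, and each $e_j$ has a left and a right endpoint.

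We also fix a complete finite-area hyperbolic metric $X_{\rm aux}$ on $S\setminus C$, with $\Tri$ as an ideal triangulation. A bi-infinite word is \emph{simple} if the geodesic of $X_{\rm aux}$ which reads it is simple. Two geodesic strands cross at most once while they follow a common chain of triangles. Whether they cross is decided by how they part at the two ends of the chain. Hence a complete geodesic of $X$ is simple if and only if its word is simple. In that case its strands meet each edge in the same order in $X$ and in $X_{\rm aux}$.

A \emph{geodesic word} of $X$ is a limit of words of complete geodesics in metrics $X_m\to X$. Along a subsequence the unfolded geodesics converge to a line, which we call the \emph{axis}. The axis meets every $e_j$, possibly at an endpoint.

\begin{lem}\label{unfold}
There is $r>0$ such that the following hold for every geodesic word of $X$.
\begin{enumerate}
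\item The axis meets the edges $e_j$ at times $t_j$ with $t_j-t_i\geq c(j-i)-K$ for $i<j$.
\item Unfold the word in a metric $X'$ within $r$ of $X$. As $j\to\pm\infty$, the edges $e_j$ converge to distinct ideal points $z_\pm(X')$, with error at most $Ke^{-c|j|}$ as seen from $e_0$. The points $z_\pm$ are analytic in $X'$, and their first two derivatives are bounded by $K$.
\end{enumerate}
\end{lem}

\begin{proof}
A geodesic turns through an angle less than $\pi$ about any vertex. So it can pivot about the same vertex only a bounded number of times in succession. Whenever it switches from a left pivot to a right pivot, or back, it travels between disjoint sides of a quadrilateral. This takes time at least $c$. The first claim follows for geodesics, and it passes to limits.

Fix $h$ with $t_{j+h}-t_j\geq1$ for all $j$. At each $e_{kh}$ take the frame tangent to the axis. In the metric $X'$, place the frame in the same position relative to the left endpoint and direction of $e_{kh}$. Let $g_k(X')$ be the M\"obius map relating consecutive frames. At $X$ it is a dilation $z\mapsto e^sz$ with $1\leq s\leq K$.

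The maps $g_k$ extend holomorphically to complex edge lengths, with uniform bounds. So for small $r$ they all send $\{|z|\geq1\}\cup\{\infty\}$ into $\{|z|>2\}\cup\{\infty\}$. By the Schwarz lemma, the images of this disc under $g_0\cdots g_k$ shrink exponentially to a point $z_+$. This point depends holomorphically on $X'$, and Cauchy's estimates bound its derivatives. The base points of the frames converge to $z_+$ at the same rate, and therefore so do the edges. The inverse maps give $z_-$ in the complementary disc.
\end{proof}

We will also use the following consequence of this argument. If every $g_k$ is within a small distance $\eta$ of such a dilation, then a disc of radius $O(\eta)$ about $\infty$ is mapped into itself. Thus $z_+$ and $z_-$ are within $O(\eta)$ of $\infty$ and $0$.

\begin{lem}\label{shadow}
For every $\epsilon>0$ there are $T$ and $\delta>0$ with the following property. Let $w$ be a bi-infinite word. Suppose that each of its subwords of length $2T+1$ is read by a complete geodesic of $X$ at distance at least $\epsilon$ from $C$. Then, in every metric within $\delta$ of $X$, the word $w$ is read by a unique complete geodesic.
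\end{lem}

\begin{proof}
Unfold $w$ in $X$, and let $A_j$ be the line supplied for the subword centred at $e_j$. Its $\epsilon$-neighbourhood immerses in $X\setminus C$, so it passes at distance at least $\epsilon$ from the endpoints of the edges of this subword. If $|i-j|\leq h$, then $A_i$ and $A_j$ meet two common edges, at distance at least $cT-K$ on either side of $e_j$. Hence they are $O(e^{-cT})$-close near $e_j$.

Take the frame at $e_{kh}$ tangent to $A_{kh}$, enlarging $h$ if necessary. In a metric within $\delta$ of $X$, the transition maps are within $\eta=O(e^{-cT}+\delta)$ of dilations. The line from $z_-$ to $z_+$ therefore passes within $O(\eta)$ of every frame, in both position and direction. If $\eta$ is small compared with $\epsilon$, this line separates the left endpoint of each $e_j$ from the right one. So it runs through the chain and projects to a geodesic reading $w$. Any such geodesic has endpoints $z_\pm$, which gives uniqueness.
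\end{proof}

\begin{lem}\label{poly}
The number of words of length $T$ which occur in simple words is bounded by a polynomial in $T$.
\end{lem}

\begin{proof}
This is the count of \cite{BS}. Such a word is read by a simple arc. The arc is determined by the number of its segments in each corner of each triangle, and by the positions of its two ends among the strands.
\end{proof}

Call a simple geodesic word of $X$ \emph{grazing} if it satisfies two conditions. Its axis passes through the left endpoint $p$ of $e_0$. Moreover, in $X_{\rm aux}$, none of its strands crosses this edge nearer to that end than strand $0$ does. For a grazing word, let $F(X')$ be the signed distance from $p$ to the line joining $z_\pm(X')$. Thus $F(X)=0$.

\begin{lem}\label{transverse}
Every $X\in\BS$ has a grazing word. For every grazing word of $X$, we have $|\nabla F(X)|\geq c$.
\end{lem}

\begin{proof}
Let $\gamma_m$ be geodesics as in the definition of $\BS$. A geodesic passing very near a cone-point sweeps out an angle close to $\pi$ about it, and so crosses an edge near that point. After passing to a subsequence, this happens at the same end of the same edge.

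Among the crossings of $\gamma_m$ which are at least this near to that end, choose one whose position in $X_{\rm aux}$ is within $1/m$ of the extreme position. Number it $0$, and orient $\gamma_m$ so that this end is on the left. Any limit of the resulting words is grazing.

Now fix a grazing word. Let $Z_+$ and $Z_-$ be the parabolic Killing fields fixing $z_+$ and $z_-$ which equal the left unit normal to the axis at $p$. Along the axis they are normal, with lengths $e^{-t}$ and $e^{t}$, where $t$ is measured from $p$. The word cuts a chord across each $\Delta_j$. Label this chord by $Z_+$ if $j\geq0$ and by $Z_-$ if $j<0$. By Lemma~\ref{unfold}, the label has size at most $Ke^{-c|j|}$ on $\Delta_j$.

Transfer the chords and their labels to the triangles of $\Tri$. We draw the chords disjointly, as in $X_{\rm aux}$. If the word is periodic, coinciding chords are counted separately.

\emph{The deformation.} Choose a base point in each triangle. Give each vertex a velocity by summing the labels of the chords which separate it from the base point. A label is taken with a plus sign if the vertex is to the left of the chord, and with a minus sign otherwise. The sums converge and are bounded by $K$. A change of base point adds a single Killing field.

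The component of a Killing field along a geodesic is constant. So the length of a side $e$ changes at a rate $\dot l_e$ equal to the sum, over the crossings of $e$, of the components of the labels along $e$, measured towards the left.

The two triangles adjacent to $e$ give the same value of $\dot l_e$. Indeed, the labels on the two sides of a crossing are equal, except at crossing $0$. There they are $Z_-$ and $Z_+$, which agree at $p\in e_0$ and hence have the same component along $e_0$. We obtain a tangent vector $\dot l$ at $X$, of norm at most $K$.

\emph{Its effect on $F$.} In each unfolded triangle $\Delta_j$, put the base point immediately to the right of chord $j$. We claim that $\Delta_{j-1}$ and $\Delta_j$ then give the same velocities to the endpoints of $e_j$.

The two sums run over the same crossings of this edge. Their terms agree, except possibly for the term from crossing $0$, which can occur if $e_j$ is a copy of $e_0$. Since crossing $0$ is nearest to the end $p$, it contributes only to the velocity of that end. The discrepancy is therefore $\pm(Z_+-Z_-)(p)=0$, proving the claim.

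So the vertices of the whole unfolded chain move with well-defined velocities, bounded by $K$. The edge lengths change at the rates $\dot l_e$. Up to a global Killing field, this motion is thus the derivative of the unfolding in the direction $\dot l$.

The frame at $e_{kh}$ moves with bounded speed. Its forward ideal endpoint therefore moves with speed $O(e^{-ck})$ as seen from $e_0$. These endpoints converge to $z_+$ uniformly on a complex neighbourhood of $X$, so their derivatives converge too. Hence $z_+$ is stationary, and so is $z_-$.

On the other hand, $p$ is separated from the base point of $\Delta_0$ only by chord $0$ and its periodic copies, if any. Each contributes a positive multiple of the left normal, and chord $0$ contributes the unit normal. Hence $|dF(\dot l)|\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bs}]
A diagonal argument shows that $\BS$ is closed. Let $U$ be a small ball in a chart, and fix $T$. Consider the words $u=(e_{-T},\dots,e_T)$ which are central subwords of grazing words of metrics in $U$. For each $u$, choose one such metric and grazing word, and let $F_u$ be the corresponding function.

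By Lemmas~\ref{unfold} and \ref{transverse}, $F_u$ has bounded second derivatives on $U$, and has gradient at least $c$ at one point. If $U$ is small enough, independently of $u$ and $T$, then $F_u$ has derivative at least $c/2$ in some fixed direction throughout $U$.

Now let $X\in U\cap\BS$ have a grazing word with central subword $u$. In the metric $X$, this word and the one chosen for $u$ have endpoints $O(e^{-cT})$ apart, by Lemma~\ref{unfold}. Hence $|F_u(X)|\leq Ke^{-cT}$. This inequality defines a subset of $U$ of measure $O(e^{-cT})$. By Lemma~\ref{poly}, polynomially many such subsets cover $U\cap\BS$. Let $T\to\infty$.
\end{proof}

\section{Counting simple closed geodesics}

We first describe the simple closed geodesics by train tracks, and then count the connected curves on a track. The size of the exponent is worked out last.

\subsection{The geometry of cells}

We recall some standard facts from \cite{PH}. Our train tracks are trivalent, and may have simple loops as components. Let $W(\tau)$ be the vector space of solutions of the switch conditions of $\tau$. Let $V(\tau)$ be the cone of positive solutions, which we assume is non-empty. If $\tau$ has $\kappa$ cusps and $o$ orientable components, then
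\begin{equation}\label{dim}
\dim V(\tau)=\kappa/2+o.
\end{equation}

Given $x\in V(\tau)$, replace each branch by a foliated rectangle whose height is its weight. This gives a foliated surface with boundary $Y(x)$, with $\chi(Y(x))=-\kappa/2$. If $x$ is integral, the leaves at half-integer heights form a multicurve. One leaf issues from each cusp, and we call it a \emph{connection} if it ends at another cusp.

Slit $Y(x)$ along all the cusp leaves for a fixed number of steps, stopping whenever two slits meet. The result is $Y(x')$, for a positive weight $x'$ on one of finitely many tracks $\tau'$. In this way $V(\tau)$ becomes the disjoint union of the cones $V(\tau')$. Each cone is embedded linearly, and integer points correspond to integer points. The number of cusps is unchanged, unless a connection has been cut, in which case it drops.

A multicurve in normal position with respect to $\Tri$ is determined by the number of its arcs in each corner of each triangle. These numbers are weights on the standard track dual to $\Tri$. Pass to the subtrack on which they are positive, and slit through $T$ triangles. This partitions the multicurves among finitely many cones $V(\tau)$, which we call \emph{cells of depth $T$}. The next $T$ edges crossed by a leaf are determined by its position relative to the slits. So all weights in a cell of depth $T$ read the same set of words of length $T$.

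\begin{lem}\label{cells}
Let $X\notin\BS$. There are finitely many disjoint cells whose connected curves are exactly the classes of the simple closed geodesics of $X$. The same cells serve for all metrics near $X$. On each of them, geodesic length extends to a continuous homogeneous function $\ell$ on the closed cone, positive away from the origin.
\end{lem}

\begin{proof}
There is $\epsilon>0$ such that, in all metrics near $X$, every complete simple geodesic has distance at least $\epsilon$ from $C$. Take $T$ and $\delta$ from Lemma~\ref{shadow}. Keep those cells of depth $2T+1$ all of whose words of length $2T+1$ are read by complete simple geodesics of $X$.

Every simple closed geodesic lies in one of these cells. Conversely, the periodic word of a curve in one of these cells is read by a geodesic, by Lemma~\ref{shadow}. This geodesic is closed by uniqueness, and it is simple because its word is. Applying Lemma~\ref{shadow} in both directions shows that nearby metrics have the same classes of simple closed geodesics.

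For a word $u$ of length $2T'+1$, let $m_u(x)$ be the transverse measure of the leaves reading $u$, counted up to reversal. It is the length of an intersection of intervals whose endpoints are linear in $x$. So it is continuous and homogeneous on the closed cone.

If $u$ occurs in the cell, let $l_u$ be the average length of the two central segments of a simple geodesic reading it. Since these geodesics stay at distance $\epsilon$ from $C$, they cross the edges at angles bounded away from zero. So $l_u$ is well defined up to $O(e^{-cT'})$. For integral $x$ it follows that
\[
\ell(x)=\sum_u l_u\,m_u(x)+O(e^{-cT'}|x|).
\]
Letting $T'\to\infty$ gives the continuous extension. Lemma~\ref{unfold} gives $\ell(x)\geq c|x|$.
\end{proof}

\subsection{Connections and connected curves}

Call $x\in V(\tau)$ \emph{generic} if every rational linear form vanishing at $x$ vanishes on $W(\tau)$. Almost every weight is generic. A generic weight may still have connections, but they must be short. The next lemma is a version for train tracks of Keane's argument for interval exchanges \cite{Ke}; compare \cite{BL}.

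\begin{lem}\label{short}
If $x$ is generic, then a connection of $Y(x)$ passes through each branch at most twice.
\end{lem}

\begin{proof}
Let $\tilde Y$ be the double cover of $Y(x)$ on which the leaves are oriented. Its deck involution preserves the orientation of the surface and reverses that of the leaves. The space $W(\tau)$ is the anti-invariant part of $H_1(\tilde Y;\mathbb R)$.

The connection lifts to two disjoint arcs, which we orient along the leaves. Their sum is an anti-invariant class $\alpha\in H_1(\tilde Y,\partial\tilde Y)$. Since the arcs are leaves, $\alpha$ has zero intersection with $x$. By genericity, it has zero intersection with every anti-invariant class. By symmetry, it also has zero intersection with every invariant class. Duality now gives $\alpha=0$.

Consequently there is a locally constant function on the complement of the two arcs which increases by one across each arc, from right to left. On a component of $\tilde Y$, its values differ by at most two. A transversal to a lifted branch crosses the arcs always in the same sense. It does so once for each passage of the connection through that branch. So there are at most two passages.
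\end{proof}

By a \emph{stratum} we mean a stratum of Abelian differentials, or of quadratic differentials with at most simple poles. Marked points are allowed. The square-tiled surfaces are the points of a lattice in period coordinates. We use the following result.

\begin{thm}[Delecroix--Goujard--Zograf--Zorich \cite{DGZZ1,DGZZ2}]\label{dgzz}
In each connected component of a stratum, the square-tiled surfaces with exactly one horizontal cylinder have a uniform positive density. That is, there is $\rho>0$ such that, for every box $U$ in period coordinates, they make up a proportion of the square-tiled surfaces in $LU$ which tends to $\rho$ as $L\to\infty$.
\end{thm}

Positivity uses the existence of a one-cylinder surface in each component \cite{Zo}.

\begin{lem}\label{count}
Let $\ell$ be continuous and homogeneous on the closure of $V(\tau)$, and positive away from the origin. The number of connected curves $x\in V(\tau)$ with $\ell(x)\leq L$ is either bounded or asymptotic to $aL^e$. Here $a>0$, and $e$ is an integer with $2\leq e\leq\dim V(\tau)$.
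\end{lem}

\begin{proof}
We induct on the dimension, and then on the number of cusps. Let $b$ be the number of branches. Slit every cusp leaf through $2b+1$ branches. It suffices to prove the claim for each of the finitely many resulting cones $V(\tau')$. If the dimension or the number of cusps has dropped, the inductive hypothesis applies.

Otherwise $V(\tau')$ is open in $W(\tau)$, and its weights have no connections of length at most $2b$. By Lemma~\ref{short}, its generic weights have no connections at all. If $\tau'$ is disconnected, then $V(\tau')$ contains no connected curves. If $\tau'$ is a loop, it contains just one. So suppose that $\tau'$ is connected and has cusps. Put $e=\dim V(\tau')$. An integral weight has connections, so $e\geq2$.

Let $x$ be generic. Every boundary component of $Y(x)$ has a cusp. Otherwise it would bound a maximal annulus of closed leaves, whose other side would contain a connection. Collapse each boundary component with $k$ cusps to a $k$-pronged star. We obtain a measured foliation of a closed surface, with a marked $k$-pronged point for each boundary component, and with no leaf joining marked points.

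By the Hubbard--Masur theorem \cite{HM}, this is the horizontal foliation of a quadratic differential $q$. Since there are no connections, $q$ has exactly these singularities. Near $q$, the imaginary parts of the period coordinates are the weights on $\tau'$. Indeed, the weights are the transverse measures of arcs across the branches, and these arcs generate the relevant relative homology. In particular, the square-tiled surfaces are those with integral weights and integral real periods. Such a surface has one horizontal cylinder exactly when its weight is a multiple of a connected curve. This condition does not involve the real periods.

Apply Theorem~\ref{dgzz} to products of a real box and an imaginary box. We find that multiples of connected curves have a uniform positive density $\rho$ among the integer weights, in a cone about $x$. This set of weights is closed under multiplication and division by integers. By M\"obius inversion, its primitive members, which are the connected curves, have density $\rho/\zeta(e)$.

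The set $\{\ell\leq1\}$ in $V(\tau')$ is bounded and Jordan measurable. Up to a set of arbitrarily small volume, it is covered by finitely many disjoint boxes in which the connected curves have a uniform positive density. The remainder contains an arbitrarily small multiple of $L^e$ lattice points after dilation by $L$. So the count divided by $L^e$ has a finite positive limit.
\end{proof}

\subsection{The main theorem}

Call the angles \emph{non-resonant} if no non-empty subsum of $\theta_1,\dots,\theta_n$ lies in $\pi\mathbb Z$. Recall the number $d(\theta)$ from \eqref{d}.

\begin{thm}\label{main}
Let $X\in\Met$ have cone-angles $\theta$.
\begin{enumerate}
\item If $X$ lies outside the closed null set $\BS$, then either $X$ has finitely many simple closed geodesics, or
\[
N_X(L)\sim a(X)\,L^{e(X)},
\]
where $a(X)>0$ and $e(X)$ is an integer with $2\leq e(X)\leq d(\theta)$. The set of isotopy classes of simple closed geodesics, and hence $e$, is locally constant on $\Met\setminus\BS$.
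\item If $\theta$ is non-resonant, then $N_X(L)=O(L^{d(\theta)})$, whether or not $X\in\BS$.
\item Suppose that no $\theta_i$ lies in $\pi\mathbb Z$. Suppose also that either $\sum_i\lfloor\theta_i/\pi\rfloor\leq4g-6+n$, or $n=1$ and $g\geq2$. Then there is a metric with angles $\theta$ near which $e=d(\theta)$ at every point outside $\BS$.
\end{enumerate}
\end{thm}

For $X\notin\BS$, sum the counts of Lemma~\ref{count} over the cells of Lemma~\ref{cells}. This proves all of the first statement except the inequality $e(X)\leq d(\theta)$. Lengths in nearby metrics are comparable, so the exponent is indeed locally constant. The remaining assertions are proved in the next subsection.

\subsection{Exponent calculations}

\begin{lem}\label{upper}
Let $X$ have non-resonant angles. For $T$ large, every cell of depth $T$ which contains a simple closed geodesic of $X$ has dimension at most $d(\theta)$.
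\end{lem}

\begin{proof}
Let the geodesic $\gamma$ lie in the cell $V(\tau)$. Since $\gamma$ has positive weights, $\tau$ is connected. For a complementary region $R$ of $\tau$ in $S$, with $\kappa(R)$ cusps, put
\[
I(R)=\kappa(R)-2\chi(R\setminus C).
\]
This index is additive when regions merge, whether by deleting branches or by cutting connections. For the standard track, it equals $1$ on the central region of each triangle and $0$ on the disc about each cone-point. Therefore $I(R)\geq1$ if $R$ contains no cone-point, and
\begin{equation}\label{total}
\sum_R I(R)=4g-4+2n.
\end{equation}

Draw $R$ in $X$ as a union of the pieces into which $\gamma$ and $\Tri$ cut the surface. Each cusp is the end of a slit, which runs between two strands of $\gamma$ through $T$ common triangles. Cut off each slit halfway, along an edge of $\Tri$. By Lemma~\ref{unfold}, the two strands are $O(e^{-cT})$-close there. So the two interior angles at the cut add up to $\pi+O(e^{-cT})$.

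The rest of the boundary of $R$ is geodesic, and the number of cusps is bounded. Gauss--Bonnet gives
\[
0<\operatorname{Area}(R)=\pi I(R)-\sum_{p\in R\cap C}\theta_p+O(e^{-cT}).
\]
As $I(R)$ is an integer and the angles are non-resonant, we conclude for large $T$ that
\begin{equation}\label{index}
I(R)>\sum_{p\in R\cap C}\theta_p/\pi
\end{equation}
for every region $R$.

Let $s$ be the number of regions. Each has $\chi(R)\leq1$, so $\kappa/2=2g-2+\sum_R\chi(R)\leq2g-2+s$. By \eqref{index}, we have $I(R)\geq1+\sum_{p\in R}\lfloor\theta_p/\pi\rfloor$. Then \eqref{total} gives
\[
s\leq4g-4+2n-\sum_i\lfloor\theta_i/\pi\rfloor.
\]
If $\tau$ is non-orientable, \eqref{dim} now bounds the dimension by the first term of \eqref{d}.

If $\tau$ is orientable, every region has an even number of cusps. Thus $I(R)$ is even, and \eqref{index} gives $I(R)\geq2+2\sum_{p\in R}\lfloor\theta_p/2\pi\rfloor$. Hence $s\leq2g-2+n-\sum_i\lfloor\theta_i/2\pi\rfloor$. The dimension is at most $2g-1+s$, which is bounded by the second term of \eqref{d}.
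\end{proof}

A geodesic of length at most $L$ has weights $O(L)$, by Lemma~\ref{unfold}. Counting lattice points in the cells of Lemma~\ref{upper} proves the second statement of Theorem~\ref{main}.

Now let $X\notin\BS$ have arbitrary angles. Shrinking all the edge lengths by a common factor close to $1$ strictly increases every angle. This produces a nearby non-resonant metric with the same value of $d$ and the same classes of simple closed geodesics. Hence $e(X)\leq d(\theta)$, which completes the first statement.

\begin{lem}\label{lower}
Consider a stratum on $S$ of complex dimension $D$. Suppose that it has a $k_i$-pronged point at the $i$th point of $C$, where $k_i\pi>\theta_i$, and that its other singularities have at least three prongs. Then there is a metric $X_0$ with angles $\theta$ such that $N_X(L)\geq cL^D$ for all $X$ near $X_0$ and all large $L$.
\end{lem}

\begin{proof}
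Take a square-tiled surface $q$ in the stratum, and let $\Gamma$ be the graph of its horizontal saddle connections. A leaf of small positive slope alternately crosses an edge of $\Gamma$ and winds many times through a horizontal cylinder. As the slope tends to zero, these leaves, straightened in $X_{\rm aux}$, converge to a lamination $\lambda$.

The leaves of $\lambda$ are the core curves of the cylinders, together with one leaf for each edge of $\Gamma$. That leaf crosses the edge and spirals towards the cores on its two sides. The complement of $\lambda$ has one ideal $k$-gon for each $k$-pronged vertex of $\Gamma$.

We make $\lambda$ geodesic by Thurston's spiralling construction \cite[Chapter~3]{Th1}. Assign to each vertex its prescribed angle $\vartheta$, taking $\vartheta=2\pi$ away from $C$. At a $k$-pronged vertex we have $\vartheta/k<\pi$. So we may assemble $k$ triangles, each with two ideal vertices and one angle $\vartheta/k$, into a regular ideal $k$-gon with a central cone-point.

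Glue these polygons along the non-closed leaves of $\lambda$. In each gluing, shear the midpoints of the two sides apart by the flat length of the corresponding edge of $\Gamma$, always in the same sense. Reversing this sense reverses every spiral, and we choose the sense which agrees with $\lambda$.

By symmetry, the two midpoints adjacent to an ideal vertex of a polygon lie on a common horocycle. So a horocycle passing once around the spikes which face one end of a cylinder returns displaced by the circumference of that cylinder. The metric completion therefore has a geodesic boundary component of this length. The two ends of each cylinder give equal lengths, and we glue them together. In the resulting metric $X_0$, the lamination $\lambda$ is geodesic and has positive distance $\epsilon$ from $C$.

Take $T$ and $\delta$ from Lemma~\ref{shadow}. Rotate $q$ so that a sufficiently small positive slope becomes horizontal, and take a small box $U$ about the rotated surface. The horizontal foliations in $U$ are carried by a fine train track neighbourhood of $\lambda$. Each word of length $2T+1$ which they read therefore occurs in $\lambda$. By Lemma~\ref{shadow}, their closed leaves are isotopic to geodesics in every metric within $\delta$ of $X_0$.

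As in the proof of Lemma~\ref{count}, Theorem~\ref{dgzz} supplies at least $cL^D$ integer weights of size $O(L)$ which are connected curves. Their geodesics have length $O(L)$. The complementary regions of the track have positive index, so distinct weights give distinct isotopy classes \cite{PH}.
\end{proof}

\begin{proof}[Proof of the third statement of Theorem~\ref{main}]
Put $m_i=\lfloor\theta_i/\pi\rfloor$, and suppose first that $\sum m_i\leq4g-6+n$. Use the quadratic stratum with $k_i=m_i+1$ and with
\[
4g-4+n-\sum_i m_i\geq2
\]
further simple zeros. By Masur and Smillie \cite{MS}, the only empty quadratic strata, apart from marked points, are $\mathcal Q(\emptyset)$, $\mathcal Q(1,-1)$, $\mathcal Q(3,1)$ and $\mathcal Q(4)$. So ours is non-empty.

Its dimension is $2g-2$ plus the number of distinguished points, namely $6g-6+2n-\sum m_i$. This equals $d(\theta)$. Indeed, the second term of \eqref{d} minus the first is $\sum\lceil m_i/2\rceil-(2g-3+n)$, which is at most zero.

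The remaining case is $n=1$, $g\geq2$ and $m_1\geq4g-4$. Gauss--Bonnet gives $\theta_1<(4g-2)\pi$, and so $d(\theta)=2g$. We use the Abelian stratum $\mathcal H(2g-2)$, which has dimension $2g$ and a single singularity with $4g-2$ prongs.

In either case $d$ is constant near $\theta$. Lemma~\ref{lower} and the first statement give $e=d(\theta)$ at all points near $X_0$ outside $\BS$.
\end{proof}

\section{Discussion}

The theorem also describes what happens when the marked point of a closed surface is perturbed into a genuine cone-point.

\begin{por}
Let $g\geq2$ and $n=1$. There are two metrics outside $\BS$ which have the same cone-angle $\theta\in(\pi,2\pi)$, and whose exponents are $6g-6$ and $6g-5$.
\end{por}

\begin{proof}
Mark a smooth closed hyperbolic surface at a point which lies on no complete simple geodesic \cite{BS}. The resulting metric lies outside $\BS$. All nearby cone metrics therefore have the same classes of simple closed geodesics as the smooth surface. By \cite{M2}, their exponent is $6g-6$. Scaling the edge lengths shows that these metrics realise every angle in some interval $(2\pi-\eta,2\pi)$. The third statement of Theorem~\ref{main} gives a metric outside $\BS$ with angle in this interval and exponent $6g-5$.
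\end{proof}

Two questions are left open by our argument. First, the deformation in Lemma~\ref{transverse} changes a cone-angle. We have therefore shown that $\BS$ is null in the space of all cone metrics, but not that it is null for each fixed choice of angles. Some restriction is needed, since simple geodesics can pass arbitrarily close to a cone-point of angle $\pi$. Second, for metrics in $\BS$ we have proved only the upper bound, and only for non-resonant angles. Infinitely many cells may be needed there, and we do not know whether the exponent of growth must still be an integer.

\begin{thebibliography}{99}
\bibitem{AMN} L.~Anagnostou, S.~Mullane and P.~Norbury, \emph{Weil--Petersson volumes, stability conditions and wall-crossing}, arXiv:2310.13281.
\bibitem{BS} J.~Birman and C.~Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology 24 (1985).
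\bibitem{BL} C.~Boissy and E.~Lanneau, \emph{Dynamics and geometry of the Rauzy--Veech induction for quadratic differentials}, Ergodic Theory Dynam. Systems 29 (2009).
\bibitem{BoS} A.~Borisenko and D.~Sukhorebska, \emph{Simple closed geodesics on regular tetrahedra in Lobachevsky space}, Sb. Math. 211 (2020).
\bibitem{DGK} J.~Danciger, F.~Gu\'eritaud and F.~Kassel, \emph{Margulis spacetimes via the arc complex}, Invent. Math. 204 (2016).
\bibitem{DGZZ1} V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich, \emph{Contribution of one-cylinder square-tiled surfaces to Masur--Veech volumes}, Ast\'erisque 415 (2020).
\bibitem{DGZZ2} V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich, \emph{Enumeration of meanders and Masur--Veech volumes}, Forum Math. Pi 8 (2020).
\bibitem{EPS} V.~Erlandsson, H.~Parlier and J.~Souto, \emph{Counting curves, and the stable length of currents}, J. Eur. Math. Soc. 22 (2020).
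\bibitem{ES} V.~Erlandsson and J.~Souto, \emph{Counting curves on orbifolds}, Trans. London Math. Soc. 9 (2022).
\bibitem{Hu} Y.~Huang, \emph{A McShane-type identity for closed surfaces}, arXiv:1203.3860.
\bibitem{HM} J.~Hubbard and H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).
\bibitem{JL} H.~Jiang and L.~Liu, \emph{Recursion formula for the volumes of moduli spaces of compact hyperbolic surfaces with cone points}, arXiv:2603.11785.
\bibitem{Ke} M.~Keane, \emph{Interval exchange transformations}, Math. Z. 141 (1975).
\bibitem{MS} H.~Masur and J.~Smillie, \emph{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment. Math. Helv. 68 (1993).
\bibitem{Mc} G.~McShane, \emph{Simple geodesics and a series constant over Teichm\"uller space}, Invent. Math. 132 (1998).
\bibitem{M1} M.~Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).
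\bibitem{M2} M.~Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).
\bibitem{Mo} G.~Mondello, \emph{Poisson structures on the Teichm\"uller space of hyperbolic surfaces with conical points}, Contemp. Math. 510 (2010).
\bibitem{PH} R.~Penner with J.~Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Studies 125 (1992).
\bibitem{TWZ} S.~P.~Tan, Y.~L.~Wong and Y.~Zhang, \emph{Generalizations of McShane's identity to hyperbolic cone-surfaces}, J. Differential Geom. 72 (2006).
\bibitem{Th1} W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes.
\bibitem{Th2} W.~Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.
\bibitem{Zo} A.~Zorich, \emph{Explicit Jenkins--Strebel representatives of all strata of Abelian and quadratic differentials}, J. Mod. Dyn. 2 (2008).
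\end{thebibliography}

\end{document}
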